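# The streaming complexity of unitarily invariant norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every unitarily invariant norm on $n\times n$ matrices, we determine up to polylogarithmic factors the best approximation that a one-pass turnstile algorithm can achieve with a given amount of memory. The answer is an explicit formula in the norms of the orthogonal projections. One bilinear sketch attains it for all norms at once, and the lower bound holds even for one-way communication. In particular, the $\tilde O(n^2/D^4)$-bit algorithm of Li and Woodruff for $D$-approximating the nuclear norm is optimal for every $D$, and we obtain the full tradeoff for every Schatten norm. We also prove that, when $p$ is not an even integer, the Schatten $p$-norm requires $n^{2-o(1)}$ bits even with $o(\log n/\log\log n)$ passes.

## 1. Introduction

A norm $N$ on $\mathbb R^{n\times n}$ is *unitarily invariant* if $N(UAV)=N(A)$ for all orthogonal $U,V$. Examples are the Schatten norms $S_p(A)=(\sum_i\sigma_i(A)^p)^{1/p}$, including the nuclear norm $S_1$ and the operator norm $S_\infty$. A *$D$-approximation* outputs a number in $[N(A),D\,N(A)]$ with probability at least $2/3$. We consider three models.

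- **Streaming.** The matrix $A$ is given by polynomially many additive updates to its entries, each a polynomially bounded integer. The algorithm retains $k$ bits between updates.
- **One-way communication.** Alice and Bob hold matrices with polynomially bounded integer entries, whose sum is $A$. They share random coins. Alice sends $k$ bits and Bob answers.
- **Linear sketching.** A measurable decoder sees the image of a real matrix $A$ under a random linear map into $\mathbb R^k$.

The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides powers of $\log n$.

### Previous results

Błasiok et al. [BBCKY] characterized the streaming complexity of symmetric norms on vectors, and asked for the space–approximation tradeoff of the nuclear norm. Li and Woodruff [LW17] gave an algorithm using $\tilde O(n^2/D^4)$ bits. Their matching lower bound applies only to estimators of the form $S_q(RAT)$.

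For linear sketches, the dimension $\tilde\Theta(n^{2-4/p}/D^4)$ is known for even $p$ and for $p=\infty$. For other $p>2$ it is known when $D\ge n^{1/q-1/p}$, where $q$ is the largest even integer below $p$ [LNW, LW16b, LLWZ].

Yang [Y] recently proved that for finite non-even $p$ and each *fixed* $D>1$, linear sketches need dimension $n^2/(\log n)^{O_{p,D}(1)}$. He deduced the corresponding one-pass bit bound using the transfer theorems of [GLWYZ, JLY]. This leaves the tradeoff in $D$ open.

To our knowledge, no superlinear bound was known for communication or for multi-pass streaming. For the nuclear norm, the communication bounds were $\tilde\Omega(\sqrt n/D)$ for simultaneous messages [AKR] and $n^{1-g(\epsilon)}$ for one-way $(1+\epsilon)$-approximation [LW16a]. The multi-pass bounds of [AKSY, AV] are also below $n$. Kacham and Woodruff [KW] proved round lower bounds for low-rank recovery, but only for linear measurements.

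### New results

Let $\varphi(s)$ be the $N$-norm of a rank-$s$ orthogonal projection, so $\varphi(0)=0$. For an integer $1\le t\le n$, put
$$\beta_t=\min_{t\le r\le n}\varphi(r)\sqrt{t/r}.$$
A *tuple* consists of integers $j\ge0$ and $1\le b\le s\le a\le n$. Its *cost* is
$$Q_t=\varphi(a)\Big(\frac sa\Big)^{\frac1{2j}}+\big(\varphi(b-1)+\beta_t\big)\Big(\frac sb\Big)^{\frac1{2j+2}},$$
with the first term omitted when $j=0$. Define
$$D_t(N)=\max\Big\{1,\ \sup_{\text{tuples}}\frac{\varphi(s)}{Q_t}\Big\}.$$

Informally, $Q_t$ is the cost of hiding $s$ singular values equal to $1$. A block of $a$ smaller values masks their first $j$ even moments, a block of $b$ larger values masks the remaining ones, and $\beta_t$ pays for noise.

**Theorem 1.** For every unitarily invariant norm $N$ and every $1\le t\le n$:

(a) A one-pass algorithm with $O(t^2\log^3n)$ bits gives an $O(D_t(N)\log^2n)$-approximation. It stores $SAS^T$, where $S$ has $O(t\log n)$ rows and does not depend on $N$.

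(b) In each of the three models, with one pass in the streaming case, a $D$-approximation with $k\le t^2$ has $D=\Omega(D_t(N)/\log^5n)$.

The implied constants are absolute.

Together with (2) below, this shows that the best approximation factor with $k$ bits is $\tilde\Theta(D_{\lceil\sqrt k\rceil}(N))$ whenever $C\log^3n\le k\le n^2$.

**Theorem 2.** Up to factors depending only on $p$, the quantity $D_t(S_p)$ equals $(n/t)^{1/p-1/2}$ for $1\le p\le2$. It equals $\max\{1,n^{1/2-1/p}t^{-1/2}\}$ for even $p$ and for $p=\infty$. If $q<p<q+2$ with $q\ge2$ even, it equals
$$\begin{cases}
n^{1/2-1/p}\,t^{-1/2},& t\le n^{1-2/q},\\[2pt]
(n^q/t^{q+2})^{(p-q)/(4p)},& n^{1-2/q}\le t\le n^{1-2/p},\\[2pt]
(n/t)^{(p-q)(q+2-p)/(4p)},& t\ge n^{1-2/p}.
\end{cases}$$

Thus the nuclear norm has complexity $\tilde\Theta(n^2/D^4)$ for all $1\le D\le\sqrt n$, in all three models. For non-even $p>2$ new exponents appear. For example, $S_3$ has complexity $\tilde\Theta(n^2/D^{24})$ for $D\le n^{1/18}$, and $\tilde\Theta(n/D^6)$ for $n^{1/18}\le D\le n^{1/6}$.

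**Theorem 3.** Let $p\in[1,\infty]$ not be an even integer. Every $P$-pass streaming $D$-approximation of $S_p$ uses at least $n^2/(D\log n)^{C_pP}$ bits.

For polylogarithmic $D$ and $P=o(\log n/\log\log n)$, this is $n^{2-o(1)}$. For $p=\infty$ and $D=\log n$ that range of $P$ is optimal, since the power method uses $O(\log n/\log\log n)$ passes and $\tilde O(n)$ bits. We do not claim that the dependence on $D$ in Theorem 3 is optimal for finite $p$. All our hard streams use deletions.

### Method

We regard an algorithm's acceptance probability as a function of the input matrix. Small memory forces the powers of the matrix Laplacian $\nabla\nabla^T$ to be small on this function after Gaussian smoothing. The spectrum can then be moved undetected along paths that preserve its low moments.

Moment-preserving paths with Gaussian smoothing also appear in [Y]. For large $D$, the smoothing noise would itself destroy the norm gap. We therefore start with negligible noise and double it repeatedly, paying for each doubling from a low-rank part of the matrix.

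Our use of hypercontractivity follows [GKKRW]. The multi-pass proof uses a clean-up step in the spirit of [GPW, GSTW]. The algorithm builds on head–tail decompositions [AN, Y] and cycle estimators [LNW, BCKLWY].

## 2. Preliminaries

Throughout, $n$ is sufficiently large, $k\ge1$, and logarithms are to base 2. The letters $C,c$ denote positive absolute constants that may change, and $\|\cdot\|$ is the operator norm. A *Gaussian* vector or matrix has independent standard normal entries.

A unitarily invariant norm is monotone in the singular values. Hence $\varphi$ is nondecreasing, and averaging shows that $\varphi(s)/s$ is nonincreasing. Splitting the singular values into dyadic blocks gives
$$\max_s\varphi(s)\sigma_s(A)\le N(A)\le(1+\log n)\max_s\varphi(s)\sigma_s(A).\tag{1}$$
Also,
$$D_n(N)=1,\qquad D_t(N)\le(t'/t)\,D_{t'}(N)\quad(t\le t'\le n).\tag{2}$$
The first claim holds because $\beta_n=\varphi(n)$. For the second, it suffices to show $\beta_{t'}\le(t'/t)\beta_t$. Let $r$ attain $\beta_t$. The case $r\ge t'$ is immediate. Otherwise $\beta_{t'}\le\varphi(t')\le(t'/r)\varphi(r)\le(t'/t)\beta_t$.

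We use three published facts.

**(F1)** [V, §5.3.1] Let $G$ be an $n\times s$ Gaussian matrix, $s\le n$. Then $\mathbb E\|G\|\le2\sqrt n$. Each of the events $\sigma_1(G)>\sqrt n+\sqrt s+u$ and $\sigma_s(G)<\sqrt n-\sqrt s-u$ has probability at most $e^{-u^2/2}$.

**(F2)** [O, Chapters 9 and 11] A polynomial $f$ of degree at most $i$ in Gaussian variables satisfies $\|f\|_{L_r}\le(r-1)^{i/2}\|f\|_{L_2}$ for $r\ge2$.

**(F3)** [CNW, Theorem 1] For all $\epsilon,\delta>0$ there is a constant $C$ with the following property. Let $G$ be a $Ct\times n$ matrix whose entries are $Ct$-wise independent and uniform on $\pm(Ct)^{-1/2}$. For each fixed $E$ with $n$ rows, with probability at least $1-\delta$,
$$\|E^T(G^TG-I)E\|\le\epsilon\big(\|E\|^2+\|E\|_F^2/t\big).$$
Limited independence suffices because the hypothesis of that theorem follows from moments of order $O(t)$ of $\|Gx\|_2^2-1$, for fixed unit vectors $x$.

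## 3. Derivatives of the acceptance probability

Put $K=\lceil5\log n\rceil$ and $m=K+1$. Let $X_1,\dots,X_{2m}$ be independent $n\times n$ matrices with independent centered normal entries of variance $n^{10}$.

Fix an algorithm and a threshold. For a real matrix $w$, let $F(w)$ be the probability that the output exceeds the threshold on the following input.

- *Linear sketch:* the input is $w$.
- *One-way protocol:* Alice receives $X=\sum_{l\text{ odd}}X_l$, and Bob receives $w-X$. This case also covers one-pass streaming.
- *Multi-pass algorithm:* the stream adds the blocks $X_1,X_3,\dots,X_{2m-1}$, then $X_2,X_4,\dots,X_{2m}$, and finally $w-\sum_lX_l$.

In the last two cases, each block is rounded entrywise to integers and clipped to $[-n^6,n^6]$. If $\|w\|_F\le n^5$, then with probability $1-o(1)$ no clipping occurs. The resulting matrix $A$ then satisfies
$$N(A-w)\le(m+1)n^2\varphi(1).\tag{3}$$

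For $1\le\eta\le2n^6$, let $F_\eta(w)=\mathbb EF(w+\sqrt\eta\,G)$ with $G$ Gaussian. This function is smooth, with bounded derivatives of every order. Let $\Delta=\nabla\nabla^T$ be the $n\times n$ matrix of differential operators
$$\Delta_{ab}=\sum_c\frac{\partial^2}{\partial w_{ac}\,\partial w_{bc}}.$$
We write $\Delta^i$ for its matrix power, so $\Delta^iF_\eta(w)$ is an $n\times n$ matrix.

Put $\tau=\eta/(2m)$, and write the noise as $\sqrt\tau\sum_{l\le2m}\xi_l$ with independent Gaussian matrices $\xi_l$. Integrating by parts once in each of $\xi_1,\dots,\xi_{2i}$ gives, for $1\le i\le m$,
$$\Delta^iF_\eta(w)=\tau^{-i}\,\mathbb E\Big[F\Big(w+\sqrt\tau\sum_l\xi_l\Big)\,\xi_1\xi_2^T\xi_3\cdots\xi_{2i}^T\Big].\tag{4}$$

We will condition on $Z_l=X_l-\sqrt\tau\,\xi_l$. Gaussian regression gives
$$\xi_l=\mu_l+\sqrt{1-\rho}\;Y_l,\qquad \rho=\frac{\tau}{\tau+n^{10}}\le n^{-4}.\tag{5}$$
Here $\mu_l$ is a function of $Z_l$, the matrices $\mu_l/\sqrt\rho$ and $Y_l$ are Gaussian, and $Y_l$ is independent of $Z_l$.

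**Lemma 4.** Consider a $k$-bit one-way protocol or a $k$-dimensional linear sketch. For $1\le i\le m$, the trace and every entry of $\Delta^iF_\eta(w)$ have absolute value at most $(6m\sqrt k/\eta)^i$.

*Proof.* By averaging, we may fix the algorithm's coins. Let
$$\Xi=\xi_1\otimes\xi_3\otimes\dots\otimes\xi_{2i-1},\qquad \Xi'=\xi_2\otimes\xi_4\otimes\dots\otimes\xi_{2i}.$$
The trace of the matrix product in (4) is
$$\sum\xi_1(a_1,b_1)\,\xi_2(a_2,b_1)\,\xi_3(a_2,b_2)\cdots\xi_{2i}(a_1,b_i).$$
Each coordinate of $\Xi$, and each coordinate of $\Xi'$, occurs in at most one term. The same holds for a single entry of the product. So each quantity of interest has the form $\langle\Xi,\Pi\Xi'\rangle$ with $\|\Pi\|\le1$.

Suppose a $\sigma$-field $\mathcal G$ depends only on odd-indexed variables, and that $\mathcal G$ and the even-indexed $\xi_l$ together determine the output. The tensor $\Xi'$ is independent of the odd-indexed variables and has identity covariance. Hence
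$$\big|\mathbb E[\mathbf 1_{\rm accept}\langle\Xi,\Pi\Xi'\rangle]\big|\le\mathbb E\big|\langle\mathbb E[\Xi\mid\mathcal G],\Pi\Xi'\rangle\big|\le\mathbb E\big\|\mathbb E[\Xi\mid\mathcal G]\big\|_2 .$$
By (4), it suffices to bound the right side by $(3\sqrt k)^i$.

For a linear sketch, let $\mathcal P$ be the orthogonal projection onto the span of the measurements. Let $\mathcal G$ be generated by the $\mathcal P\xi_l$ with $l$ odd. Then $\mathbb E[\Xi\mid\mathcal G]=\mathcal P\xi_1\otimes\dots\otimes\mathcal P\xi_{2i-1}$, whose expected norm is at most $k^{i/2}$.

For a protocol, let $\mathcal G$ be generated by $Z=(Z_l)_{l\text{ odd}}$ and Alice's message. This choice is valid because Bob's input in (4) is
$$w-\sum_{l\text{ odd}}Z_l+\sqrt\tau\sum_{l\text{ even}}\xi_l.$$
Condition on $Z$. For a unit tensor $V$, (5) shows that $\langle V,\Xi\rangle$ is a polynomial of degree at most $i$ in the $Y_l$. Its $L_2$ norm is at most
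$$M=\prod_{l=1,3,\dots,2i-1}(1+\|\mu_l\|_F^2)^{1/2}.$$
Let $E$ be the event that a particular message is sent, and let $\alpha_E$ be its conditional probability. Hölder's inequality and (F2) with $r=k+1$ give
$$\|\mathbb E[\Xi\mathbf 1_E\mid Z]\|_2\le\alpha_E^{1-1/r}k^{i/2}M.$$
There are at most $2^k$ messages, so $\sum_E\alpha_E^{1-1/r}\le2^{k/r}\le2$. Also $\mathbb EM\le(1+\rho n^2)^{i/2}\le2^{i/2}$. The total is at most $2(2k)^{i/2}\le(3\sqrt k)^i$. ∎

## 4. Moving the spectrum

For a finite list $x=(x_l)$ of nonnegative weights, let
$$M_x=\sum_l\sqrt{x_l}\,g_lh_l^T,\qquad\Psi(\eta,x)=\mathbb EF_\eta(M_x),$$
where the $g_l,h_l\in\mathbb R^n$ are independent Gaussian vectors. Define the *moments* $p_1=\eta+\sum_lx_l$ and $p_i=\sum_lx_l^i$ for $i\ge2$.

**Lemma 5.** Suppose all entries of $\Delta^mF_\eta$ are bounded in absolute value by $(\Lambda/\eta)^m$. Along any $C^1$ path $(\eta,x)$,
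$$|\dot\Psi|\le\sum_{i=1}^K|\dot p_i|\,\sup_w|\operatorname{tr}\Delta^iF_\eta(w)|+n^2(\Lambda/\eta)^m\sum_lx_l^K|\dot x_l|.$$

*Proof.* Put $A_i=\mathbb E\operatorname{tr}\Delta^iF_\eta(M_x)$. For a fixed $l$, put $T_i=\mathbb E[g_l^T\Delta^iF_\eta(M_x)g_l]$. The heat equation gives $\partial_\eta\Psi=A_1/2$. Applied conditionally on $g_l$, it also gives $\partial_{x_l}\Psi=T_1/2$.

Write $g=g_l$ and $h=h_l$. Integrating by parts in $g_a$ and then in $h_c$ gives
$$\begin{aligned}
T_i&=A_i+\sqrt{x_l}\sum_{a,b,c}\mathbb E\big[g_bh_c\,\partial_{ac}(\Delta^i)_{ab}F_\eta(M_x)\big]\\
&=A_i+x_l\sum_{a,b,c,d}\mathbb E\big[g_bg_d\,\partial_{dc}\partial_{ac}(\Delta^i)_{ab}F_\eta(M_x)\big]=A_i+x_lT_{i+1}.
\end{aligned}$$
Thus $T_1=\sum_{i\le K}x_l^{i-1}A_i+x_l^KT_m$, and $|T_m|\le n^2(\Lambda/\eta)^m$. In the chain rule, the coefficient of $A_i$ is $\dot p_i/(2i)$. ∎

To keep the moments fixed, we use auxiliary weights. Let $C_0$ be a large absolute constant. The *reservoir* $\mathcal R(M,u)$ is the list containing $M$ copies of $C_0u\,a^2$ for each $a=1,\dots,K$.

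**Lemma 6.** Let $\delta_1,\dots,\delta_K$ be $C^1$ functions on $[0,1]$ that vanish at $0$. Suppose $\delta_i$ has total variation at most $Mu^i$. Then the weights of $\mathcal R(M,u)$ can be moved along a $C^1$ path so that their $i$-th power sum changes by exactly $\delta_i$, for every $i\le K$. Each weight stays in $(0,2C_0K^2u]$ and has total variation at most $C_0u$.

*Proof.* Write the weights as $C_0uz_a$, starting from $z_a=a^2$. We must solve
$$\sum_az_a^{i-1}\dot z_a=v_i:=\frac{\dot\delta_i}{iM(C_0u)^i}\qquad(1\le i\le K).$$
The solution is $\dot z_a=\sum_i\ell_{a,i}v_i$, where $\ell_{a,i}$ is the coefficient of $z^{i-1}$ in the Lagrange polynomial
$$\ell_a(z)=\prod_{b\ne a}\frac{z-z_b}{z_a-z_b}.$$
At the starting point,
$$|\ell_a(0)|=\prod_{b\ne a}\frac{b^2}{|b^2-a^2|}=\frac{2\,(K!)^2}{(K-a)!\,(K+a)!}\le2.$$

Consider the box in which $|z_b-b^2|\le1/10$ for all $b$. The sums $\sum_bb^{-2}$ and $\sum_{b\ne a}|b^2-a^2|^{-1}$ are bounded by absolute constants, so $|\ell_a(0)|\le C$ throughout the box. There we also have $\sum_b1/z_b\le2$. Since $\ell_a(z)=\ell_a(0)\prod_{b\ne a}(1-z/z_b)$, we get $|\ell_{a,i}|\le C2^i$.

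While the solution stays in the box, each $z_a$ therefore has total variation at most $C\sum_{i\ge1}(2/C_0)^i$. This is less than $1/10$ for large $C_0$. So the solution never leaves the box, and it exists on all of $[0,1]$. ∎

**Proposition 7.** Fix a tuple $(j,a,b,s)$, and let $4C_0K^2\Lambda\le t\le n$. Suppose a $D$-approximation of $N$ satisfies the following, for every threshold and all $\eta\in[1,2n^6]$:

1. The entries of $\Delta^mF_\eta$ are bounded in absolute value by $(\Lambda/\eta)^m$.
2. If $b=1$, then also $|\operatorname{tr}\Delta^iF_\eta|\le(\Lambda/\eta)^i$ for $j<i\le K$.

Then $D\ge c\,\varphi(s)/(K^2Q_t)$.

*Proof.* Let $r\ge t$ attain $\beta_t$, and let $\eta_*$ be the power of two in $[n^6,2n^6)$. Put
$$y_*=\eta_*/t,\qquad y=y_*(b/s)^{1/(j+1)}.$$
Start with noise variance $1$ and the following weights:

- a reservoir $\mathcal R(r,\eta/r)$ for each $\eta\in\{1,2,4,\dots,\eta_*/2\}$;
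- the reservoir $\mathcal R(a,y(s/a)^{1/j})$, if $j\ge1$;
- the reservoir $\mathcal R(b,y_*)$, if $b\ge2$;
- $s$ weights equal to zero.

*Creating the noise.* For $\eta=1,2,4,\dots,\eta_*/2$ in turn, raise the variance linearly from $\eta$ to $2\eta$. By Lemma 6, the reservoir $\mathcal R(r,\eta/r)$ can compensate, so that $p_1,\dots,p_K$ stay constant.

*Creating the signal.* In one further step, raise the $s$ zero weights linearly to $y$. This adds $sy^i$ to $p_i$. We have
$$sy^i\le a\big(y(s/a)^{1/j}\big)^i\quad(1\le i\le j),\qquad sy^i\le by_*^i\quad(i>j).$$
So the reservoir of size $a$ can compensate for the moments with $i\le j$. If $b\ge2$, the reservoir of size $b$ compensates for the others. If $b=1$, we leave those moments uncompensated. Their contribution in Lemma 5 is then at most
$$\sum_{i\ge1}(y_*\Lambda/\eta_*)^i=\sum_{i\ge1}(\Lambda/t)^i=o(1).$$

In a step that starts at variance $\eta$, at most $(2K+1)n$ weights move. Each has size and total variation at most $2C_0K^2\eta/t\le\eta/(2\Lambda)$. So the last term in Lemma 5 contributes at most $(2K+1)n^32^{-m}\le1/n$ per step. There are $O(\log n)$ steps.

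Let $w_0$ and $w_1$ be the random matrices $M_x+\sqrt\eta\,G$ at the two ends of the path. We have shown
$$|\mathbb EF(w_0)-\mathbb EF(w_1)|=o(1).\tag{6}$$

*The norm of $w_0$.* A sum of $M\le n$ terms $g_lh_l^T$ has rank at most $M$. By (F1), its expected operator norm is at most $4n$. Hence $\mathcal R(M,u)$ contributes at most $CnK^2\sqrt u\,\varphi(M)$ to $\mathbb EN(w_0)$.

The contributions of the reservoirs of size $r$ form a geometric series, and $\varphi(r)\sqrt{\eta_*/r}=\beta_t\sqrt{y_*}$. Also $\varphi(b)\le2\varphi(b-1)$ for $b\ge2$. Finally,
$$n\sqrt y\,Q_t\ge n\beta_t\sqrt{y_*}\ge n^{7/2}\varphi(1),$$
which dominates both the initial noise and the rounding error (3). Therefore
$$\mathbb EN(w_0)\le CK^2n\sqrt y\,Q_t .$$

*The norm of $w_1$.* Conditionally on all the $g_l$, the columns of $w_1$ are independent and normal, with covariance $\Sigma=\eta_*I+\sum_lx_lg_lg_l^T$. Put $s'=\lceil s/4\rceil$, and apply (F1) to $s'$ of the vectors of weight $y$. With probability $1-o(1)$, the matrix $\Sigma$ has $s'$ eigenvalues of size at least $yn/9$. Project onto the corresponding eigenvectors and apply (F1) again. With probability $1-o(1)$ we get $\sigma_{s'}(w_1)\ge n\sqrt y/9$, and so
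$$N(w_1)\ge n\sqrt y\,\varphi(s)/36 .$$

*Conclusion.* There are $O(n\log^2n)$ weights, each of size $O(K^2n^6)$. So both $w_0$ and $w_1$ have Frobenius norm at most $n^5$ with probability $1-o(1)$, and (3) applies.

Take the threshold $C'DK^2n\sqrt y\,Q_t$ with $C'$ large. Markov's inequality and correctness of the algorithm give $\mathbb EF(w_0)\le0.4$. If $D<c\,\varphi(s)/(K^2Q_t)$ with $c$ small, correctness also gives $\mathbb EF(w_1)\ge0.6$. This contradicts (6). ∎

**Proof of Theorem 1(b).** By Lemma 4, hypotheses 1 and 2 hold for every tuple with $\Lambda=6mt$. Let $t'=\lceil4C_0K^2\Lambda\rceil=O(t\log^3n)$. If $t'\le n$, Proposition 7 and (2) give
$$D\ge cD_{t'}(N)/K^2\ge cD_t(N)/\log^5n.$$
If $t'>n$, then (2) gives $D_t(N)\le n/t=O(\log^3n)$, and the claim follows from $D\ge1$. ∎

## 5. A universal sketch

We now prove Theorem 1(a). Put $J=\lceil\log n\rceil$. Let $G,H$ be as in (F3), with $\epsilon=1/20$, a small constant $\delta$, and $C$ large. Let $G_1,\dots,G_{2J}$ be $t\times n$ matrices whose entries are 4-wise independent and uniform on $\pm t^{-1/2}$. All these matrices are independent, and $S$ is obtained by stacking them.

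Up to known scalings, $SAS^T$ consists of $O(t^2\log^2n)$ integers of $O(\log n)$ bits. The random seeds also fit in $O(t^2\log^3n)$ bits.

If $\Gamma$ is any of these sign matrices and has $T$ rows, direct expansion gives
$$\mathbb E\,\Gamma^T\Gamma=I,\qquad\mathbb E\langle\Gamma^T\Gamma-I,M\rangle^2\le2\|M\|_F^2/T.\tag{7}$$
By Chebyshev's inequality, $G$ and $H$ therefore preserve any fixed squared Frobenius norm within a factor $1\pm1/4$, with probability at least $1-\delta$.

Write $\sigma_i=\sigma_i(A)$. For a matrix $M$, let $M_h$ be its best rank-$h$ approximation, and let $e(M)=\|M-M_t\|_F/\sqrt t$. Define
$$B=GAH^T,\qquad\theta=60\,e(B),\qquad h=\#\{i:\sigma_i(B)>\theta\},$$
$$R=A-AH^T(B_h)^+GA,$$
where $^+$ denotes the pseudoinverse. The sketch determines $B$, $\theta$, $h$ and every $G_aRG_b^T$.

**Lemma 8.** With probability at least $0.9$, the following all hold:

1. $5e(A)\le\theta\le120e(A)$.
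2. $\sigma_i(B)/4\le\sigma_i\le3\sigma_i(B)$ for $i\le h$, and $\sigma_i\le3\theta$ for $i>h$.
3. $\|R\|\le C\theta$.

*Proof.* We use (F3) and Frobenius norm preservation a bounded number of times. Write $e=e(A)$, $A'=A_{2t}$ and $E=A-A'$. Then $\|E\|\le e$ and $\|E\|_F^2\le te^2$. Consequently $\|GE\|$, $\|EH^T\|$ and $\|GEH^T\|$ are all at most $2e$. Also, $G$ preserves squared lengths within $1\pm3\epsilon$ on the column space of $A'$, and $H$ does so on its row space.

*Item 1.* First, $te(GA)^2\le\|G(A-A_t)\|_F^2\le2te^2$. For the reverse bound, put $u=\sum_{t<i\le2t}\sigma_i^2$ and $v=\|E\|_F^2$. Then $u+v=te^2$ and $t\|E\|^2\le u$. Both $GA'$ and $GE$ equal $GA$ times an orthogonal projection, so their singular values are dominated by those of $GA$. Hence
$$te(GA)^2\ge u/2,\qquad te(GA)^2\ge\|GE\|_F^2-t\|GE\|^2\ge v/2-2u.$$
Adding five times the first inequality to the second gives $e(GA)^2\ge e^2/12$. Repeating the argument for $(GA)^T$ and $H$ gives $e/12\le e(B)\le2e$.

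*Item 2.* The singular values of $GA'H^T$ are within a factor 2 of those of $A'$. Thus $\sigma_i\le2\sigma_i(B)+5e$ and $\sigma_i(B)\le2\sigma_i+2e$. Now use item 1.

*Item 3.* There are matrices $U,V$ of norm at most 2 with $UGA'=A'=A'H^TV$. Up to errors of operator norm $O(e)$, we therefore have
$$A\approx UBV,\qquad AH^T\approx UB,\qquad GA\approx BV.$$
The matrices $B(B_h)^+$ and $(B_h)^+B$ are orthogonal projections, and $B(B_h)^+B=B_h$. Also $\theta\|(B_h)^+\|\le1$. Substituting gives $R=U(B-B_h)V+O(e)$, which has norm $O(\theta)$. ∎

Condition on these conclusions, and define
$$E_j=\Big(\theta^{2j}+\sum_i\min(\sigma_i,\theta)^{2j}\Big)^{1/(2j)}.$$

**Lemma 9.** The sketch yields numbers $\hat E_j$ such that, with probability at least $0.9$, we have $cE_j\le\hat E_j\le CE_j$ for all $1\le j\le J$.

*Proof.* Since $A-R$ has rank at most $h$, we have $\sigma_{i+h}(R)\le\sigma_i$ and $\sigma_{i+h}\le\sigma_i(R)$. With Lemma 8, this gives
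$$(cE_j)^{2j}\le\operatorname{tr}(RR^T)^j+(h+1)\theta^{2j}\le(CE_j)^{2j}.\tag{8}$$
In particular, $\|R\|_F^2\le CE_1^2\le Ct\theta^2$.

Let $W_a=G_a^TG_a$. By cyclicity of the trace, the sketch determines
$$\zeta_j=\operatorname{tr}\big(W_1RW_2R^T\cdots W_{2j-1}RW_{2j}R^T\big).$$
Substitute $W_a=I+V_a$ and expand. The constant term is $\operatorname{tr}(RR^T)^j$. The other $4^j-1$ terms are centered and uncorrelated. Each has the form
$$\operatorname{tr}(V_{a_1}M^{(1)}\cdots V_{a_l}M^{(l)}),$$
where the $M^{(i)}$ are nonempty alternating products of $R$ and $R^T$, of total length $2j$.

This is a multilinear form in independent matrices, and its coefficient tensor has norm $\prod_i\|M^{(i)}\|_F$. By (7), its second moment is at most
$$(2/t)^l\prod_i\|M^{(i)}\|_F^2\le(C\theta)^{4j}.$$
So $\operatorname{Var}\zeta_j\le(C\theta)^{4j}$. Apply Chebyshev's inequality with failure probability $2^{-j}/10$. This gives $|\zeta_j-\operatorname{tr}(RR^T)^j|\le(C\theta)^{2j}$ for all $j\le J$. By (8), we may take $\hat E_j=(|\zeta_j|+(h+1)\theta^{2j})^{1/(2j)}$. ∎

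**The estimator.** Put
$$\hat\sigma_s=\begin{cases}\sigma_s(B),&s\le h,\\ \min_{1\le j\le J}\hat E_j\,s^{-1/(2j)},&s>h.\end{cases}$$
Since $s\min(\sigma_s,\theta)^{2j}\le E_j^{2j}$, Lemmas 8 and 9 give $\sigma_s\le C\hat\sigma_s$ for all $s$. We output $C\log n\cdot\max_s\varphi(s)\hat\sigma_s$, which is at least $N(A)$ by (1). It remains to prove
$$\varphi(s)\hat\sigma_s\le C\log n\cdot D_t(N)\,N(A).\tag{9}$$

For $s\le h$, this follows from Lemma 8 and (1). Let $s>h$. For every $r>t$ we have $\sigma_r\le N(A)/\varphi(r)\le N(A)\sqrt{t/r}/\beta_t$. Summing the squares gives
$$\theta\beta_t\le C\sqrt{\log n}\;N(A).\tag{10}$$

Define $\gamma_1=\theta$, and $\gamma_b=\min(\sigma_{b-1},\theta)$ for $2\le b\le n$. Then $\varphi(b-1)\gamma_b\le N(A)$ for all $b$. Moreover,
$$E_j^{2j}\le2\sum_b\gamma_b^{2j}\le C\log n\cdot\max_b b\gamma_b^{2j}.$$
Let $b_j$ attain this maximum. With $y=c\hat\sigma_s/\sqrt{\log n}$, we obtain
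$$\gamma_{b_j}\ge y\,(s/b_j)^{1/(2j)}\qquad(1\le j\le J).$$

If $b_J>s$, then $\sigma_s\ge\gamma_{b_J}\ge y/\sqrt2$, and (9) follows.

Otherwise, let $j\ge0$ be least such that $b:=b_{j+1}\le s$. Since $\gamma_b\le\theta$, (10) gives
$$y\big(\varphi(b-1)+\beta_t\big)(s/b)^{1/(2j+2)}\le C\sqrt{\log n}\;N(A).$$
If $j=0$, take $a=n$. If $j\ge1$, take $a=b_j>s$, which satisfies
$$y\,\varphi(a)(s/a)^{1/(2j)}\le2\varphi(a-1)\gamma_a\le2N(A).$$
In both cases, the tuple $(j,a,b,s)$ has $yQ_t\le C\sqrt{\log n}\,N(A)$. Since $\varphi(s)\le D_t(N)Q_t$, we obtain (9).

The success events do not involve $N$, so the guarantee holds for all norms simultaneously. This proves Theorem 1(a). ∎

## 6. Schatten norms

We prove Theorem 2. Here $\varphi(s)=s^{1/p}$ for $s\ge1$. The quantity $\beta=\beta_t$ equals $t^{1/p}$ for $p\le2$, and $n^{1/p}\sqrt{t/n}$ for $p\ge2$. We must minimize
$$\frac{Q_t}{\varphi(s)}=\Big(\frac sa\Big)^{\frac1{2j}-\frac1p}+\big(\varphi(b-1)+\beta\big)\,b^{-\frac1{2j+2}}\,s^{\frac1{2j+2}-\frac1p},\tag{11}$$
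where the first term is absent for $j=0$.

If $2j\ge p$, the first term is at least 1. If $2j+2\le p$, the second term is at least $1/2$ when $b\ge2$, and at least $\beta$ when $b=1$. The value $\beta$ is attained at $j=0$, $b=s=1$. So these cases, together with the $1$ in the definition of $D_t$, contribute $\Theta(\max\{1,1/\beta\})$. This settles even $p$ and $p=\infty$.

It remains to treat $q:=2j<p<q+2$. Up to constants, the second term of (11) is minimized over all $b\ge1$ at $b_*=\max\{1,\beta^p\}$.

If $q=0$, then $b_*=t$ and the best choice is $s=n$. This gives $\varphi(s)/Q_t\asymp(n/t)^{1/p-1/2}$.

Let $q\ge2$. The first term of (11) is at least $n^{1/p-1/q}$. For $t\le n^{1-2/q}$ this is at least $\beta$, so $D_t\asymp1/\beta$ in that range.

For $t\ge n^{1-2/q}$, put $\Gamma=(n/t)^{(q+2)/2}\,b_*/n$. With the best choices $a=n$ and $b=b_*$, expression (11) is comparable to
$$(s/n)^{\frac1q-\frac1p}+\Gamma^{-\frac1{q+2}}(s/n)^{\frac1{q+2}-\frac1p}.$$
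The first term increases with $s$ and the second decreases. They balance at $s=n\Gamma^{-q/2}$, which gives
$$\varphi(s)/Q_t\asymp\Gamma^{(p-q)/(2p)}.$$
This choice satisfies $b_*\le s\le n$, because $(t/n)^{(q+2)/2}\le b_*/n\le(t/n)^{q/2}$. Rounding $b_*$ and $s$ up changes only constants.

We have $b_*=1$ for $t\le n^{1-2/p}$, and $b_*=n(t/n)^{p/2}$ otherwise. Substituting gives the last two formulas in the theorem. These values are at least 1, since $\Gamma\ge1$. They are also at least $1/\beta$. Indeed, the middle formula equals $1/\beta$ at $t=n^{1-2/q}$ and decreases more slowly, since $(q+2)(p-q)\le2p$. In the last range, $1/\beta\le1$. ∎

We record one consequence for later use. Suppose $p$ is finite and non-even, and $\beta_t^p\ge2$. Then the tuple just found has
$$b\ge2,\qquad\varphi(s)/Q_t\ge c_p(n/t)^{\kappa_p},\tag{12}$$
where $c_p,\kappa_p>0$ depend only on $p$.

## 7. Several passes

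To apply Proposition 7 to multi-pass algorithms, we need a replacement for Lemma 4. The idea is that $P$ passes allow an algorithm to follow a vector through only $O(P)$ consecutive factors of the product in (4).

**Lemma 10.** Let $P\le\log n$ and $\ell=4P+1$. Consider a $P$-pass algorithm with $k$ bits of memory. For $\ell\le i\le m$, every entry of $\Delta^iF_\eta(w)$ has absolute value at most $(\Lambda/\eta)^i$, where
$$\Lambda=Cn\log^2n\cdot(k/n^2)^{1/(4\ell)}.$$

*Proof.* Put
$$\lambda=100m^2\sqrt k,\qquad\varepsilon=\sqrt{2\lambda/n}.$$
Then $n^{-1/2}\le\varepsilon\le C\log n\cdot(k/n^2)^{1/4}$. By (4), it suffices to prove
$$\big|\mathbb E[\mathbf 1_{\rm accept}\,(\xi_1\xi_2^T\cdots\xi_{2i}^T)_{ab}]\big|\le(Cn\,\varepsilon^{1/\ell})^i.\tag{13}$$
An entry of this product has second moment $n^{2i-1}$. So (13) follows from Cauchy–Schwarz if $\varepsilon\ge1$. Assume $\varepsilon<1$.

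**Step 1: a protocol with independent inputs.** Fix the algorithm's coins and condition on all the $Z_l$. The block $X_l$ is now a function of $Y_l$. The last block of the stream is the fixed matrix $w-\sum_lZ_l$.

Give $Y_l$ to player $l$. The players simulate the algorithm by writing its state on a blackboard after each block. Anyone can simulate the last block. The protocol uses at most $2mPk\le m^2k$ bits. It has $2P$ *phases*, and in each phase only the players of one parity are *active*.

Given the transcript at any point of a deterministic blackboard protocol, the inputs remain independent. A player's conditional law changes only when that player writes.

To simplify notation, transpose all even-indexed matrices, so that the product in (13) becomes $\xi_1\xi_2\cdots\xi_{2i}$. Put
$$\bar Y_l=\frac{Y_l}{3\sqrt n}\,\mathbf 1\{\|Y_l\|\le3\sqrt n\}.$$
Call a pair of unit vectors $(u,v)$ *large* for player $l$ if $|u^T\bar Y_lv|>\varepsilon$. This implies $|u^TY_lv|>3\varepsilon\sqrt n$, an event of prior probability at most $e^{-8\lambda}$.

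**Step 2: clean-up.** We refine the protocol. Each player $l$ maintains two public orthogonal projections $L_l,R_l$, initially zero. A pair $(u,v)$ of unit vectors is *new* if $L_lu=0$ or $R_lv=0$. After each phase, each active player runs the following procedure.

> Let $\nu$ be the law of the player's input given the blackboard. By a fixed public rule, greedily choose new pairs $(u_1,v_1),(u_2,v_2),\dots$ such that each set
> $$\Omega_a=\{(u_a,v_a)\text{ is large}\}\setminus(\Omega_1\cup\dots\cup\Omega_{a-1})$$
> has $\nu$-measure at least $e^{-\lambda}$. Stop when no such pair remains, and let $\Omega_0$ be the complement of the chosen sets.
>
> The player announces the index $a$ of the set containing the input. If $a=0$, the procedure ends. Otherwise we call the announcement a *hit*. Add $u_a$ to the range of $L_l$ if $L_lu_a=0$, and otherwise add $v_a$ to the range of $R_l$. Then repeat the procedure.

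Each announcement has at most $e^\lambda+1\le e^{2\lambda}$ possible values. Each player has at most $2n$ hits. In total, at most $2mP\le m^2$ announcements are not hits.

Let $d=\lfloor\lambda/20\rfloor$, so $d\ge4m^2\sqrt k$. We show that $d$ hits are unlikely. The number of partial transcripts ending at the $d$-th hit is at most
$$2^{m^2k}e^{2\lambda(d+m^2)}\le2^{m^2k}e^{3\lambda d}.$$
In any such transcript, at least $d/2$ hits enlarge a left projection, or at least $d/2$ enlarge a right projection. Among hits of one kind, the matrices $uv^T$ belonging to one player are orthonormal. The corresponding variables $u^TY_lv$ are therefore independent under the prior. So the transcript has probability at most $e^{-4\lambda d}$. The probability of reaching $d$ hits is thus at most $2^{m^2k}e^{-\lambda d}\le e^{-\lambda}$.

Call an announcement *unlucky* if it is $0$ and $\nu(\Omega_0)<e^{-\lambda/2}$. Each announcement is unlucky with probability at most $e^{-\lambda/2}$. Call a transcript *clean* if it has fewer than $d$ hits and no unlucky announcement.

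Let *time $r$* be the end of the clean-up after phase $r$, and let time $0$ be the start. Write $L_l^r,R_l^r$ for the projections at time $r$, and put
$$V_l^r=L_l^r\,\bar Y_l\,R_l^r.$$
Given a clean transcript at time $r$, every new pair is large with probability at most $e^{-\lambda/2}$. This follows from the stopping rule, or from the prior bound if the player has not yet been active. Since
$$\bar Y-L\bar YR=(I-L)\bar Y+L\bar Y(I-R),$$
all fixed unit vectors $u,v$ satisfy
$$\Pr\big[\,|u^T(\bar Y_l-V_l^r)v|>2\varepsilon\ \big|\ \text{that transcript}\,\big]\le2e^{-\lambda/2}.\tag{14}$$

The ranges of $R_{l-1}^r$ and $L_{l+1}^r$ are determined by the transcript and have dimension at most $d$. Apply (14) to $1/4$-nets of their unit spheres, which give at most $81^d\le e^{\lambda/4}$ pairs. With conditional probability at least $1-2e^{-\lambda/4}$,
$$\|R_{l-1}^r(\bar Y_l-V_l^r)L_{l+1}^r\|\le4\varepsilon.\tag{15}$$

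Let $\pi$ be the final transcript. Let $\mathcal E$ be the event that $\pi$ is clean and that (15) holds for all $1<l<2m$ and $0\le r\le2P$. Every prefix of a clean transcript is clean, so a union bound gives $\Pr[\mathcal E^c]\le ne^{-\lambda/4}$.

**Step 3: long products are small.** Assume $\mathcal E$. Let $e_r$ be the largest norm of a product $V_l^rV_{l+1}^r\cdots V_{l+2r}^r$ of $2r+1$ consecutive factors. Every factor has norm at most 1, and $e_0=0$.

For $r\ge1$, such a product contains a block of $2r-1$ consecutive factors that begins and ends with players inactive in phase $r$. The projections of inactive players, and hence their matrices $V_l$, are the same at times $r-1$ and $r$.

Each of the $r-1$ active players in the block has two inactive neighbors. For such a player $l$, (15) at times $r-1$ and $r$ gives
$$\|R_{l-1}^r(V_l^r-V_l^{r-1})L_{l+1}^r\|\le8\varepsilon.$$
Replace the active factors one at a time by their values at time $r-1$. This yields $e_r\le e_{r-1}+8(r-1)\varepsilon$. Hence $e_{2P}\le\ell^2\varepsilon$.

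Call $\pi$ *good* if $\Pr[\mathcal E^c\mid\pi]<\varepsilon$. A good transcript is clean. By Markov's inequality, $\pi$ is good with probability at least $1-e^{-\lambda/8}$.

Fix a good $\pi$ and put $U_l=\mathbb E[\bar Y_l\mid\pi]$. By (14),
$$\|U_l-\mathbb E[V_l^{2P}\mid\pi]\|\le2\varepsilon+4e^{-\lambda/2}\le3\varepsilon.$$
The matrices $V_l^{2P}$ are independent given $\pi$, so the product of their conditional means is the conditional mean of their product. Therefore
$$\|U_lU_{l+1}\cdots U_{l+\ell-1}\|\le\ell^2\varepsilon+\varepsilon+3\ell\varepsilon\le2\ell^2\varepsilon.\tag{16}$$

**Step 4: proof of (13).** Consider the event that some $\|Y_l\|>3\sqrt n$ or some $\|\mu_l\|>3\sqrt{\rho n}$. By (F1), it has probability at most $4me^{-n/2}$. By Cauchy–Schwarz, it contributes at most 1 to (13).

Now fix values of the $Z_l$ for which all $\|\mu_l\|\le3\sqrt{\rho n}$. In the remaining contribution, each $\xi_l$ is replaced by $\bar\xi_l=\xi_l\mathbf 1\{\|Y_l\|\le3\sqrt n\}$. The transcript determines acceptance, and the $\bar\xi_l$ are independent given it. So this contribution is at most
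$$\mathbb E_\pi\Big\|\prod_{l=1}^{2i}\mathbb E[\bar\xi_l\mid\pi]\Big\|.$$

By (5), the matrix $\mathbb E[\bar\xi_l\mid\pi]/(3\sqrt n)$ is within $n^{-2}$ of $\sqrt{1-\rho}\,U_l$. In particular its norm is at most 2. For good $\pi$, (16) shows that any $\ell$ consecutive such matrices have a product of norm at most $3\ell^2\varepsilon$.

Split the $2i$ factors into blocks of length $\ell$ and a remainder. Good transcripts contribute at most
$$(36n)^i(3\ell^2\varepsilon)^{\lfloor2i/\ell\rfloor}\le(Cn\,\varepsilon^{1/\ell})^i.$$
The other transcripts contribute at most $(36n)^ie^{-\lambda/8}\le1$. Since $n\varepsilon^{1/\ell}\ge1$, this proves (13). ∎

**Proof of Theorem 3.** Let $\omega=(D\log n)^{C'}$, where $C'\ge5$ is large in terms of $p$, and let $\ell=4P+1$. We may assume that $\omega^\ell\le n$, and that $\omega^p\le n$ if $p$ is finite. Otherwise the claimed bound is less than 1 for large $C_p$. In particular, $P\le\log n$ and $\ell\le m$.

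Suppose $k\le n^2/\omega^{12\ell}$, and put $t=\lceil n/\omega\rceil$. Lemma 10 holds with $\Lambda\le Cn\log^2n/\omega^3$. So $\Lambda'=\omega\Lambda$ satisfies $4C_0K^2\Lambda'\le t$. We apply Proposition 7 with $\Lambda'$. Its first hypothesis follows from Lemma 10.

If $p$ is finite, our assumptions give $\beta_t^p\ge2$. The tuple in (12) has $b\ge2$, so the second hypothesis is vacuous. We obtain $D\ge c_p\,\omega^{\kappa_p}/K^2$.

If $p=\infty$, take $j=\lfloor\log n/\log\omega\rfloor\ge\ell$, together with $a=n$ and $b=s=1$. For $j<i\le K$, Lemma 10 gives
$$|\operatorname{tr}\Delta^iF_\eta|\le n(\Lambda/\eta)^i\le(\Lambda'/\eta)^i,$$
which is the second hypothesis. The cost is $Q_t=n^{-1/(2j)}+\sqrt{t/n}\le3\omega^{-1/2}$. We obtain $D\ge c\sqrt\omega/K^2$.

In both cases the conclusion is false for large $C'$. Hence $k>n^2/\omega^{12\ell}\ge n^2/(D\log n)^{60C'P}$. ∎

## References

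[AKR] A. Andoni, R. Krauthgamer, I. Razenshteyn. Sketching and embedding are equivalent for norms. STOC 2015.

[AKSY] S. Assadi, G. Kol, R. Saxena, H. Yu. Multi-pass graph streaming lower bounds for cycle counting, MAX-CUT, matching size, and other problems. FOCS 2020.

[AN] A. Andoni, H. L. Nguyen. Eigenvalues of a matrix in the streaming model. SODA 2013.

[AV] S. Assadi, Vishvajeet N. Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. STOC 2021.

[BBCKY] J. Błasiok, V. Braverman, S. Chestnut, R. Krauthgamer, L. F. Yang. Streaming symmetric norms via measure concentration. STOC 2017.

[BCKLWY] V. Braverman, S. Chestnut, R. Krauthgamer, Y. Li, D. Woodruff, L. F. Yang. Matrix norms in data streams: faster, multi-pass and row-order. ICML 2018.

[CNW] M. Cohen, J. Nelson, D. Woodruff. Optimal approximate matrix product in terms of stable rank. ICALP 2016.

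[GKKRW] D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. STOC 2007.

[GLWYZ] E. Gribelyuk, H. Lin, D. Woodruff, H. Yu, S. Zhou. Lifting linear sketches: optimal lower bounds and adversarial robustness. STOC 2025.

[GPW] M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. FOCS 2017.

[GSTW] U. Girish, M. Sinha, A. Tal, K. Wu. Fourier growth of communication protocols for XOR functions. FOCS 2023.

[JLY] Jiang, Liu, Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.

[KW] P. Kacham, D. Woodruff. Lower bounds on adaptive sensing for matrix recovery. NeurIPS 2023.

[LLWZ] Y. Li, H. Lin, D. Woodruff, Y. Zhang. Streaming algorithms with large approximation factors. arXiv:2207.08075, 2022.

[LNW] Y. Li, H. L. Nguyen, D. Woodruff. On approximating matrix norms in data streams. SIAM J. Comput. 48(6), 2019.

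[LW16a] Y. Li, D. Woodruff. On approximating functions of the singular values in a stream. STOC 2016.

[LW16b] Y. Li, D. Woodruff. Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings. APPROX/RANDOM 2016.

[LW17] Y. Li, D. Woodruff. Embeddings of Schatten norms with applications to data streams. arXiv:1702.05626, 2017.

[O] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[V] R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In *Compressed Sensing*, Cambridge University Press, 2012.

[Y] L. F. Yang. Near-optimal bounds for sketching the Schatten norms. arXiv:2608.22247, 2026.
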